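# Hyperbolic indices and negative jet curvature characterize Kobayashi hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dinh, Nguyen and Vu proved that a projective manifold is Kobayashi hyperbolic if its $k$-th hyperbolic index exceeds $2(3^{k-1}-1)$. We lower this threshold to $0$, remove projectivity, and prove the converse. This settles their conjecture that hyperbolicity is equivalent to positivity of the limiting index. We also prove Demailly's conjecture that every compact hyperbolic directed manifold has nondegenerate negative $k$-jet curvature for large $k$.

## 1. Results

Let $(X,V)$ be a *compact directed manifold*: $X$ is a compact complex manifold and $V\subset T_X$ is a nonzero holomorphic subbundle. It is *hyperbolic* if every holomorphic map $\mathbb C\to X$ tangent to $V$ is constant. For $V=T_X$ this is Kobayashi hyperbolicity.

Fix a Hermitian form $\omega$ on $X$. Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\alpha(\xi)=-i\alpha(\xi,\bar\xi)$ for a $(1,1)$-form $\alpha$. Put
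$$\mathbf k(\xi)=\inf\{\lambda>0:\ \lambda f'(0)=\xi,\ f:\mathbb D\to X\text{ tangent to }V\},\qquad \mathfrak k=\inf_{0\ne\xi\in V}\frac{\mathbf k(\xi)^2}{\omega(\xi)}.$$
By Brody's lemma, $(X,V)$ is hyperbolic if and only if $\mathfrak k>0$ [Dem, §1].

Let $(X_k,V_k)$ be the Demailly–Semple tower. Thus $(X_0,V_0)=(X,V)$, the manifold $X_k=\mathbb P(V_{k-1})$ carries the tautological bundle $L_k=\mathcal O_{X_k}(-1)$, and $V_k\subset T_{X_k}$ is the preimage of $L_k$. We omit pull-backs from the notation. The projections induce maps $L_k\to L_{k-1}$, with composite $\sigma_k:L_k\to L_1$. Set $X_k^{\rm sing}=\{\sigma_k=0\}$ and $X_k^\circ=X_k\setminus X_k^{\rm sing}$.

A metric $g$ on $L_k$ means a squared norm. Its weight in a local holomorphic frame $e$ is $\log g(e)$, and $\Theta_g=dd^c\log g(e)$. For any smooth metric $h_k$ on $L_k$, the *hyperbolic index* of [DNV] is
$$\operatorname{hyp}^{(k)}=\inf_T\,\langle T,\Theta_{h_k}\rangle .$$
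Here $T$ runs over the positive closed currents of bidimension $(1,1)$ on $X_k$ that are directed by $V_k$, have no mass on $X_k^{\rm sing}$, and satisfy $\langle T,\omega\rangle=1$. Allowing $dd^c$-closed currents gives $\operatorname{hyp}_*^{(k)}\le\operatorname{hyp}^{(k)}$. The superscript $(\infty)$ denotes the supremum over $k$. In [DNV], $X$ is Kähler and $V=T_X$, but the definition needs neither assumption.

Following [Dem], $(X,V)$ has *nondegenerate negative $k$-jet curvature* if $L_k$ has a singular metric whose weights are quasi-plurisubharmonic (quasi-psh) and locally bounded on $X_k^\circ$, and whose current $\Theta$ dominates a Hermitian form on $V_k$.

### Previous results

- Demailly proved that nondegenerate negative $k$-jet curvature implies hyperbolicity [Dem, Theorem 7.8]. He conjectured the converse for large $k$ [Dem, Conjecture 7.13], and showed that no fixed $k$ works for all hyperbolic surfaces [Dem, Theorem 8.2].
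- Dinh, Nguyen and Vu proved that $X\subset\mathbb P^n$ is hyperbolic if $\operatorname{hyp}^{(k)}(X,\omega_{\rm FS})>2(3^{k-1}-1)$. They also proved that a compact Kähler manifold is hyperbolic if a smaller, cohomological index $\underline{\operatorname{hyp}}^{(k)}$ is positive [DNV, Theorem 1.1]. They showed that Demailly's condition implies $\operatorname{hyp}^{(\infty)}>0$, and conjectured that hyperbolicity is equivalent to $\operatorname{hyp}^{(\infty)}>0$ [DNV, Theorem 1.2 and Conjecture 9.12].

When $V$ has rank one, the leafwise Poincaré metric is continuous and provides negative curvature [Can]. To my knowledge both conjectures were open in higher rank, the second in both directions.

### New results

**Theorem 1.** *For a compact directed manifold the following are equivalent.*

- (a) *$(X,V)$ is hyperbolic.*
- (b) *$(X,V)$ has nondegenerate negative $k$-jet curvature for all large $k$.*
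- (c) *$\operatorname{hyp}_*^{(\infty)}>0$.*
- (d) *$\operatorname{hyp}^{(\infty)}>0$, that is, $\operatorname{hyp}^{(k)}>0$ for some $k$.*

Call $g$ *admissible of order $k$* if it is a smooth metric on $L_k|_{X_k^\circ}$ whose weights extend to quasi-psh functions on $X_k$. Let $\mathfrak c$ be the supremum of the numbers $c$ for which some admissible $g$, of some order $k$, satisfies $\Theta_g\ge c\,\omega$ on $V_k|_{X_k^\circ}$.

**Theorem 2.** *One always has $\operatorname{hyp}_*^{(\infty)}=\mathfrak c$. If $(X,V)$ is hyperbolic, then*
$$\operatorname{hyp}^{(\infty)}\ge\operatorname{hyp}_*^{(\infty)}\ge\mathfrak k/\pi .$$

The constant is sharp: equality holds for a compact curve with its Poincaré metric. Section 6 gives a hyperbolic surface to which neither criterion of [DNV, Theorem 1.1] applies for any $k$, and an application to hypersurfaces.

The proof has two main steps. Section 3 shows that the limiting Euler characteristic of a system of currents can be computed using metrics whose curvature is bounded below. This lets us pass to limits even when mass escapes to $X_k^{\rm sing}$. Section 4 shows that such a system is carried by convergent germs of curves if its Euler characteristic is finite, and proves a Gauss–Bonnet inequality for it. The currents themselves come from Hahn–Banach duality, as in [Sul], or from entire curves, as in [McQ, DNV].

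## 2. Metrics and jet measures

The letter $C$ denotes varying positive constants. Fix three smooth functions on $\mathbb R$:

- $\theta$, with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$;
- $\gamma$, convex, zero on $[3,\infty)$, with $\gamma''\ge1$ on $[0,2]$;
- $\Gamma$, convex, zero on $(-\infty,0]$, with $\Gamma'=1$ on $[1,\infty)$.

We use the following facts from [Dem, §§5–6, especially Theorem 6.8].

The manifold $X_k^\circ$ parametrizes $k$-jets of unparametrized smooth germs of curves tangent to $V$. Over it we identify $L_1,\dots,L_k$ with the tangent line to the germ. Over $X_k^{\rm sing}$, the bundle $V_k$ projects to zero in $T_X$.

The direct image of $L_k^{-m}$ on $X$ is the vector bundle $E_{k,m}$ of *invariant jet differentials* of weight $m$. These are the polynomials $P(f)$ in $f',\dots,f^{(k)}$, with holomorphic coefficients, such that $P(f\circ\varphi)=(\varphi')^mP(f)\circ\varphi$.

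### Metrics

Fix Hermitian forms $\omega_k\ge3\omega$ on $X_k$, and put
$$h_k=\omega_{k-1}|_{L_k},\qquad w_k=\log(h_k/\omega)\ge1.$$
Then $w_k$ is an exhaustion of $X_k^\circ$, the form $dd^cw_k$ extends smoothly to $X_k$, and $w_k\le w_{k+1}+C$.

For admissible $g$, we regard $\Theta_g$ as a smooth form on $X_k^\circ$. Admissibility is equivalent to $g\le Ch_k$ and $\Theta_g\ge-C\omega_k$. It is preserved by raising the order, by geometric means, and by sums, because
$$\Theta_g\ge\sum_\alpha\frac{g_\alpha}{g}\,\Theta_{g_\alpha}\qquad\text{if }g=\sum_\alpha g_\alpha. \tag{2.1}$$
We need two families of admissible metrics.

First, $\Theta_{h_l}$ is positive on the fibres of $X_l\to X_{l-1}$. So there are positive integers $p_1\gg\dots\gg p_k$ such that $\sum p_l\Theta_{h_l}$ is positive on the fibres of $X_k\to X$. After multiplying them by a common integer, $\mathcal L_k=\bigotimes L_l^{-p_l}$ is relatively very ample over $X$. The metric $b_k=(\prod h_l^{p_l})^{1/\sum p_l}$ satisfies
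$$b_k\ge\omega,\qquad \Theta_{b_k}\ge\varepsilon_k\omega_k-C_k\omega\quad(\varepsilon_k>0), \tag{2.2}$$
and $\Theta_{b_k}$ extends smoothly to $X_k$.

Second, give $E_{k,m}$ a Hermitian metric. The evaluation map $\mathrm{ev}:L_k^m\to E_{k,m}^*$ does not vanish on $X_k^\circ$. Put $g_{k,m}(\xi)=\|\mathrm{ev}(\xi^m)\|^{2/m}$. Since $E_{k,m}$ is a bundle on $X$, we have $\Theta_{g_{k,m}}\ge-C\omega$. For each local section $P$ of $E_{k,m}$, locally over $X$,
$$|P|^{2/m}\le Cg_{k,m}\le C'h_k. \tag{2.3}$$

Let $\mathcal P$ be the countable set of finite sums of metrics $b_k$ and $g_{k,m}$. Every $g\in\mathcal P$ satisfies $\Theta_g\ge-C_g\,\omega$.

The next lemma is of Skoda–El Mir type; compare [DNV, §3.1].

**Lemma 3.** *Let $T$ be a positive $dd^c$-closed current of bidimension $(1,1)$ on $X_k$. All integrals below are over $X_k^\circ$.*

1. *$\int_{w_k\le R}dw_k\wedge d^cw_k\wedge T\le CR$ for $R\ge1$.*
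2. *$\mathbf 1_{X_k^\circ}T$ is $dd^c$-closed, and is closed if $T$ is closed.*
3. *If $F\in C^\infty(X_k^\circ)$ is bounded above and the negative part of $dd^cF\wedge T$ has finite mass, then $\int dd^cF\wedge T\le0$.*
4. *If $g,g'$ are admissible of order $k$, then $\Theta_g\wedge T$ has finite mass, and $g\le Cg'$ implies $\int\Theta_g\wedge T\le\int\Theta_{g'}\wedge T$.*

*Proof.* For (1), expand $\langle T,dd^c\gamma(w_k/R)\rangle=0$.

For (2), put $\theta_R=\theta(w_k/R)$. By (1), the measures $d\theta_R\wedge d^c\theta_R\wedge T$ and $dd^c\theta_R\wedge T$ have mass $O(1/R)$. Test $T$ against $dd^c(\theta_R\phi)$ for a smooth function $\phi$, or against $d(\theta_R\beta)$ for a smooth $1$-form $\beta$. Apply Cauchy–Schwarz and let $R\to\infty$.

For (3), the function $\Gamma(F-\varepsilon w_k+R)$ has compact support in $X_k^\circ$. Convexity gives
$$\int\Gamma'(F-\varepsilon w_k+R)\,dd^c(F-\varepsilon w_k)\wedge T\le0 .$$
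Let $R\to\infty$ and then $\varepsilon\to0$.

For (4), apply (3) to $\log(g/h_k)$, to $\log(g'/h_k)$, and then to $\log(g/g')$. ∎

### Jet measures

Let $Z=\varprojlim X_k^\circ$ be the space of formal smooth curves tangent to $V$. A *cylinder function* is a smooth function on some $X_k^\circ$.

A $(1,1)$-form $\alpha$ on $X_k^\circ$ defines a function $\alpha/\omega$ on $X_{k+1}^\circ$, the ratio of the two forms on $L_{k+1}$. Put
$$\Delta F=dd^cF/\omega,\qquad \kappa_g=\Theta_g/\omega,\qquad \nabla F=\partial_tF/\sqrt{2\pi\,\omega(\partial_t)},$$
where $t$ is a parameter on the curve. Changing $t$ multiplies all the $\nabla F$ by the same unimodular factor. The usual product and chain rules hold; for example, $\Delta\gamma(F)=\gamma'(F)\Delta F+\gamma''(F)|\nabla F|^2$.

A finite positive Borel measure $\mu$ on $Z$ is a *harmonic jet measure* if, for every $k$, we have $\omega_k/\omega\in L^1(\mu)$ and the current
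$$\langle T_k,\alpha\rangle=\int(\alpha/\omega)\,d\mu$$
on $X_k$ is $dd^c$-closed. It is *closed* if all the $T_k$ are closed. Each $T_k$ is positive, is directed by $V_k$, and has no mass on $X_k^{\rm sing}$. Set
$$e_k(\mu)=\int\kappa_{h_k}\,d\mu=\langle T_k,\Theta_{h_k}\rangle .$$
By Lemma 3(4), this sequence increases to a limit $e_\infty(\mu)\le+\infty$.

**Lemma 4.** *Let $k_n\to\infty$. Let $S^n$ be positive directed currents of bidimension $(1,1)$ on $X_{k_n}$, with no mass on $X_{k_n}^{\rm sing}$ and with $\langle S^n,\omega\rangle=1$. Suppose that their push-forwards $S^n_k$ to each $X_k$ satisfy $dd^cS^n_k\to0$, and that*
$$\limsup_n\int\Theta_g\wedge S^n\le c\qquad(g\in\mathcal P).$$
*Then there is a harmonic probability jet measure $\mu$ with $\int\kappa_g\,d\mu\le c$ for all $g\in\mathcal P$. If $dS_k^n\to0$ for all $k$, then $\mu$ is closed.*

*Proof.* By (2.2), the masses of the $S_k^n$ are bounded for fixed $k$. Along a diagonal subsequence they converge to compatible, directed, $dd^c$-closed currents $S_k$.

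The probability measures $S_k\wedge\omega$ are carried by $X_k^\circ$, since $\omega$ vanishes on $V_k$ over $X_k^{\rm sing}$. By Kolmogorov's theorem they are the marginals of a measure $\mu$ on $Z$.

For a form $\alpha$ on $X_k$, we have $\alpha=(\alpha/\omega)\,\omega$ on $V_{k+1}|_{X_{k+1}^\circ}$. Hence $T_k$ is the push-forward of $\mathbf 1_{X_{k+1}^\circ}S_{k+1}$, and Lemma 3(2) gives the required closedness.

Finally, let $g\in\mathcal P$ have order $k$. Then $\kappa_g$ is continuous and bounded below on $X_{k+1}^\circ$, and $\int\Theta_g\wedge S^n=\int\kappa_g\,S^n_{k+1}\wedge\omega$. The inequality follows from weak convergence of probability measures on $X_{k+1}^\circ$. ∎

## 3. Jet differentials compute the Euler characteristic

**Theorem 5.** *Every harmonic jet measure satisfies $e_\infty(\mu)=\sup_{g\in\mathcal P}\int\kappa_g\,d\mu$.*

The inequality $\ge$ is Lemma 3(4). For the converse, fix $j\ge2$ and write $h=h_j$, $w=w_j$. We study the asymptotics of jets under the measures
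$$\nu_R=R^{-1}\mathbf 1_{\{R\le w\le2R\}}|\nabla w|^2\,\mu .$$
Their masses are bounded, by Lemma 3(1).

Write $F=o_\nu(1)$ if $\nu_R(|F|>\varepsilon)\to0$ as $R\to\infty$, for every $\varepsilon>0$. Write $F=O_\nu(1)$ if $\lim_{M\to\infty}\limsup_{R\to\infty}\nu_R(|F|>M)=0$. A function counts as infinite where it is undefined. Clearly $1/w=o_\nu(1)$, and Markov's inequality gives
$$q/|\nabla w|^2=o_\nu(1)\qquad\text{for all }q\in L^1(\mu). \tag{3.1}$$
In particular, $\nabla F/\nabla w=o_\nu(1)$ if $F$ is smooth on some $X_k$. Unmarked integrals in this section and the next are taken against $\mu$.

### Step 1. We have $w_{j+1}/w=O_\nu(1)$

The functions $G=R\gamma(w/R)$ and $H=1-\theta(w_{j+1}/(MR))$ are smooth on $X_{j+1}$. Expanding $\int\Delta(GH)=0$ gives
$$\nu_R(w_{j+1}\ge2MR)\le C\int_{w_{j+1}\ge MR}|\Delta w|+\int|G\,\Delta H|+2\int|\nabla G||\nabla H| .$$
The first term tends to $0$ as $R\to\infty$. By Lemma 3(1), the others are at most $C/M$ and $C/\sqrt M$.

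### Step 2. A l'Hôpital rule

Let $u$ be a real cylinder function with $|u|\le Cw_l$ and $\Delta u\in L^1(\mu)$. Put $\nabla_lu=\nabla u-(u/w_l)\nabla w_l$. Then
$$\Delta\frac{u^2}{w_l}=\frac{2u}{w_l}\Delta u-\frac{u^2}{w_l^2}\Delta w_l+\frac2{w_l}|\nabla_lu|^2 .$$
Lemma 3(3), applied to $u^2/w_l-C^2w_l\le0$, yields
$$\int|\nabla_lu|^2/w_l<\infty. \tag{3.2}$$

Take $l=j+1$. We have $\nabla u-(u/w)\nabla w=\nabla_lu-(u/w)\nabla_lw$, and (3.2) applies to both $u$ and $w$. Hence, for fixed $M$,
$$\int_{w_l\le Mw}\Big|\frac{\nabla u}{\nabla w}-\frac uw\Big|^2d\nu_R\le C_M\int_{w\ge R}\frac{|\nabla_lu|^2+|\nabla_lw|^2}{w_l}\longrightarrow0 .$$
With Step 1, this proves
$$\frac{\nabla u}{\nabla w}=\frac uw+o_\nu(1)\qquad\text{if }|u|\le Cw_{j+1}\text{ and }\Delta u\in L^1(\mu). \tag{3.3}$$

### Step 3. Bounded meromorphic functions have small derivative

*Let $P,Q$ be holomorphic near a compact set $K\subset X_k$, where $k\ge j$. Suppose that $F=P/Q$ and $(\log|Q|)/w$ are $O_\nu(1)$ over $K$. Then $\nabla F/\nabla w=o_\nu(1)$ over $K$.*

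The statement is local, so we may represent $\sigma_j$ by a holomorphic function $s$. Then $w+\log|s|^2$ is smooth. Let $\chi$ be a cutoff equal to $1$ on $K$. For a positive integer $M$, put
$$\varphi=\log(|P|^2+|Q|^2+|s|^{2M})-C,$$
with $C$ chosen so that $\varphi\le0$ on $\operatorname{supp}\chi$. This function is psh and is finite on $X_k^\circ$. For some $M'$, we have $\varphi\ge-M'R$ on $K\cap\{w\le2R\}$ for all $R\ge1$.

For $A\ge1$, let $G(t)=(t+M'+1)_+^3+A^{-1}(At+1)_+^3$. Then $G'\ge1$ on $[-M',0]$, and $(G')^2/G''$ is bounded on $(-\infty,0]$, with $0/0=0$.

The function $\chi^2G(\varphi/R)$ is $C^2$ on $X_k$, so its Laplacian has integral zero. Absorbing the cross term in the term containing $G''$ gives
$$\frac1R\int\chi^2G'(\varphi/R)\,\Delta\varphi\le4\int|\nabla\chi|^2\,\frac{(G')^2}{G''}(\varphi/R)-\int G(\varphi/R)\,\Delta(\chi^2).$$
By dominated convergence and $\int\Delta(\chi^2)=0$, the right side tends to $4\frac{G'(0)^2}{G''(0)}\int|\nabla\chi|^2$. This is arbitrarily small for large $A$. Therefore
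$$R^{-1}\int_{K\cap\{w\le2R\}}\Delta\varphi\longrightarrow0 .$$

On $\{|F|\le M,\ |Q|\ge|s|^M\}$, the formula for the Fubini–Study metric gives $|\nabla F|^2\le(2+M^2)^2\Delta\varphi$. By hypothesis, the complement of this set has arbitrarily small limiting $\nu_R$-mass when $M$ is large. The assertion follows.

### Step 4. Typical jets are asymptotically monomial

Near any point of $X_j$ we can make the following choices:

- a local coordinate $z$ on $X$ with $dz\ne0$ on $L_1$;
- sections $P_0,Q_0$ of $\mathcal L_{j-1}$, defined over an open subset of $X$, such that $Q_0\neq0$ near the point and $y=P_0/Q_0$ satisfies $dy\ne0$ on $L_j$.

The second choice is possible by relative very ampleness. Cover $X_j$ by finitely many compact sets $K$ near which such choices hold, and work over one of them.

Through the maps $L_{j-1}\to L_l$, both $P_0$ and $Q_0$ are invariant jet differentials of a common weight $m_0$. We have
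$$\omega\asymp|dz|^2,\qquad h\asymp|dy|^2,\qquad |Q_0|^{2/m_0}\asymp b_{j-1}\ge\omega. \tag{3.4}$$

The function $s=dz/dy$ represents $\sigma_j$. By (3.1), $\nabla s/s=-(1+o_\nu(1))\nabla w$. So we may discard the formal curves on which $\nabla s=0$. On every other formal curve $x$, use the parameter $t=\log(s/s(x))$. Then
$$\delta:=\partial_t=\frac{s}{\nabla s}\,\nabla=-(1+o_\nu(1))\frac{\nabla}{\nabla w}.$$
Put
$$\eta=\delta y,\qquad\lambda_i=\delta^i\log\eta,\qquad\beta=\frac{\log|\eta|}{\log|s|}.$$
We claim that, over $K$,
$$\beta=O_\nu(1),\qquad\min(\beta,0)=o_\nu(1),\qquad\lambda_1=\beta+o_\nu(1),\qquad\lambda_i=o_\nu(1)\quad(i\ge2). \tag{3.5}$$

Call a local holomorphic function $Q$ on some $X_k$ a *good denominator* if $(\log|Q|)/w=O_\nu(1)$ over compact sets. Consider the ring of meromorphic functions over $K$ that can everywhere be written locally with good denominators.

For $k\ge j$, let a dot denote differentiation of functions on $X_k$ along a local frame of $L_{k+1}$. The result is a holomorphic function on an open subset of $X_{k+1}$. By (3.1),
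$$|s/\dot s|^2\asymp e^{w_{k+1}}/|\nabla s/s|^2=o_\nu(1).$$
So $\dot s$ is a good denominator. Since $\delta F=s\dot F/\dot s$, our ring is stable under $\delta$.

Now take $k=j$. Then $|\dot y|^2\asymp e^{w-w_{j+1}}$, so $\dot y$ is a good denominator by Step 1. Thus $\eta=s\dot y/\dot s$, its inverse, and all the $\lambda_i$ belong to the ring.

Under changes of trivialization, the pair $(s,\dot s)$ transforms by invertible holomorphic matrices. It therefore defines a global section $\mathbf s$ of a holomorphic rank two bundle on $X_{j+1}$. Choose a Hermitian metric on this bundle and put
$$u=\log\|\mathbf s\|^2+w_{j+1}.$$
Then $-C\le u\le w_{j+1}+C$. The metric $e^u\omega=\|\mathbf s\|^2h_{j+1}$ is admissible, so $\Delta u\in L^1(\mu)$.

The function $w_{j+1}+\log|s\dot y|^2$ is smooth. Hence, locally on $X_{j+1}$,
$$u=\Phi(x,\zeta)-\log|\eta|^2,\qquad\zeta=s/\dot s,$$
where $\Phi$ is smooth in $x\in X_{j+1}$ and $\zeta\in\mathbb C$. We know that $\zeta=o_\nu(1)$, and Step 3 gives $\delta\zeta=o_\nu(1)$. Using (3.1), Step 1 and (3.3), we obtain
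$$\beta=u/w+o_\nu(1),\qquad\lambda_1=-\delta u+o_\nu(1)=u/w+o_\nu(1).$$
This proves the first three assertions of (3.5). The last follows inductively from Step 3, since $\lambda_{i+1}=\delta\lambda_i$.

### Step 5. Wronskians

*For every $\varepsilon>0$ there is $g\in\mathcal P$ with $g\ge\omega$ and*
$$\limsup_{R\to\infty}\nu_R\big(g<he^{-\varepsilon w}\big)\le\varepsilon. \tag{3.6}$$

We use Wronskians as invariant jet differentials, as in [Bro]. We enlarge the linear system by functions from the base, following Steinmetz's idea for moving targets [Ste].

Work over $K$ and fix $\beta_0\ge0$. Let $B$ be the least positive integer with $(1+\beta_0)/B<\beta_0+\varepsilon$. Then $b\beta_0<1+\beta_0$ for $0\le b<B$. For $A\ge2$, put $N=AB$ and let $W$ be the Wronskian of
$$z^aP_0^bQ_0^{B-1-b},\qquad0\le a<A,\quad0\le b<B .$$
Multiplying all entries of a Wronskian by $F$ multiplies it by $F^N$. Reparametrizing all entries by $\varphi$ contributes $(\varphi')^{N(N-1)/2}$. So $W$ is a local section of some $E_{k,m}$, with
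$$m=Nm_0(B-1)+N(N-1)/2 .$$

On a formal curve $x$, put $\hat z=(z-z(x))/(s\eta)(x)$ and $\hat y=(y-y(x))/\eta(x)$. In the parameter $t$,
$$\hat y'=\exp\Big(\sum_{i\ge1}\lambda_it^i/i!\Big),\qquad\hat z'=e^t\hat y'.$$
The Wronskian of the $\hat z^a\hat y^b$ at $t=0$ is therefore a polynomial $\mathcal W(\lambda_1,\dots,\lambda_N)$. A triangular change of basis gives
$$W(\partial_t)=Q_0(\partial_t)^{N(B-1)}\,(s\eta)^{N(A-1)/2}\,\eta^{N(B-1)/2}\,\mathcal W(\lambda). \tag{3.7}$$

We have $\mathcal W(\beta_0,0,\dots,0)\ne0$. Indeed, at this value the $\hat z^a\hat y^b$ span the same space as

- the functions $e^{(a(1+\beta_0)+b\beta_0)t}$, whose exponents are distinct, if $\beta_0>0$;
- the functions $t^be^{at}$, if $\beta_0=0$.

In both cases this is the solution space of a linear differential equation of order $N$ with constant coefficients. Its Wronskian never vanishes.

Since $|\eta|=|s|^\beta$, equations (3.4) and (3.7) give $|W(\partial_t)|^{1/m}\ge C^{-1}|s|^{\ell(\beta)}$ for $\lambda$ near $(\beta_0,0,\dots,0)$, where
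$$\ell(\beta)=\frac{(1+\beta)\big(2m_0(B-1)+A-1\big)+\beta(B-1)}{2m_0(B-1)+AB-1}.$$
As $A\to\infty$, we have $\ell(\beta_0)\to(1+\beta_0)/B$. Fix $A$ with $\ell(\beta_0)<\beta_0+\varepsilon$.

Now $h(\partial_t)\asymp|s|^{2\beta}$ and $e^{-w}\asymp|s|^2$. By (2.3), it follows that $g_{k,m}\ge he^{-\varepsilon w}$ whenever $w$ is large and $(\beta,\lambda_1,\dots,\lambda_N)$ lies in a small neighbourhood of $(\beta_0,\beta_0,0,\dots,0)$.

Finitely many such neighbourhoods suffice for all $\beta_0\in[0,M]$. By (3.5), the jets that they miss have arbitrarily small limiting $\nu_R$-mass if $M$ is large. Sum the corresponding metrics over these neighbourhoods and over the finitely many sets $K$, and add $b_1$. This proves (3.6).

### Step 6. Conclusion

Take $g$ as in (3.6), and now put $u=\log(1+h/g)$. Then $0\le u\le2w$, and $\Delta u=\kappa_{g+h}-\kappa_g$ is integrable. By (3.6),
$$\limsup_R\int(u/w)\,d\nu_R\le C\varepsilon,$$
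with $C$ independent of $\varepsilon$. Evaluating $\theta$ and its derivatives at $w/R$, we have
$$\Delta(\theta u)=\theta\,\Delta u+\frac uR\theta'\Delta w+\frac2R\theta'\operatorname{Re}\big(\nabla_ju\,\overline{\nabla w}\big)+\frac uw\Big(2\theta'+\frac wR\theta''\Big)\frac{|\nabla w|^2}R .$$
All terms are integrable, by (3.2) with $l=j$ and Lemma 3(1). The same estimates show that the integrals of the second and third terms tend to $0$.

Since $\theta u$ is bounded, Lemma 3(3) applied to $\pm\theta u$ gives $\int\Delta(\theta u)=0$. Letting $R\to\infty$ gives $\int\Delta u\le C\varepsilon$. By Lemma 3(4),
$$e_j(\mu)\le\int\kappa_{g+h}\le\int\kappa_g+C\varepsilon .$$
As $\varepsilon$ and $j$ are arbitrary, Theorem 5 follows. ∎

## 4. Convergence and a Gauss–Bonnet inequality

The results of this section are analogues of the laminarity theorems for limits of curves with controlled genus [Duj, Din], and of Gauss–Bonnet for laminations [Can]. The proofs do not use those theorems.

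### A function measuring the radius of convergence

Given local coordinates $(z,y)\in\mathbb C\times\mathbb C^{\dim X-1}$ on $X$, call the open subset $\{dz|_{L_1}\ne0\}$ of $X_1$ a *chart*. Over a chart, a point $x\in Z$ is a formal graph $y=\sum a_i\,(z-z(x))^i$.

Along curves, $da_i/dz=(i+1)a_{i+1}$. By induction, the components of $(z')^{2i-1}a_i$ are invariant jet differentials of weight $2i-1$ for $i\geq1$. Put
$$M_k=\max\Big(1,\max_{2\le i\le k}|a_i|^{1/(i-1)}\Big).$$

**Lemma 6.** *There are smooth exhaustions $\Psi_k$ of $X_k^\circ$, for $k\ge2$, and a constant $C$ independent of $k$, with the following properties. Write $q=C\omega_1/\omega$.*

1. *$0\le\Psi_k\le\Psi_{k+1}$ and $\Psi_k\le3w_k+C_k$.*
2. *Over a compact subset of a chart, $|\Psi_k-2\log M_k|$ is bounded uniformly in $k$.*
3. *$\Delta\Psi_k\ge C^{-1}e^{\Psi_k/2}-q$.*

*Proof. Change of chart.* Over a compact subset of the intersection of two charts, we have $\tilde M_k\le CM_k$ with $C$ independent of $k$. To see this, consider the polynomial curve $p(t)=(z+t,\sum_{i\le k}a_it^i)$. It satisfies
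$$|p'(t)-p'(0)|\le6M_k|t|\qquad\text{for }M_k|t|\le1/2.$$
So in the second coordinates it contains a graph of bounded slope over a disc of radius $1/(CM_k)$. This graph has the same $k$-jet as $x$, and Cauchy's estimates give the assertion.

*Local construction.* In a chart, define $\psi\ge0$ by
$$e^{-\psi}+\sum_{i=2}^k|a_i|^2e^{-(i-1)\psi}=1. \tag{4.1}$$
It is smooth and increases with $k$. The number $\Lambda=e^{\psi/2}$ lies in $[M_k,2M_k]$. Put
$$c_i=\Lambda^{1-i}a_i,\qquad S^2=\Lambda^{-2}+\sum_{i=2}^ki^2|c_i|^2\ge1 .$$

Along a curve, for holomorphic $F$ we have
$$\partial_z\partial_{\bar z}\big(|F|^2e^{-n\psi}\big)=e^{-n\psi}\big(|F'-n\psi_zF|^2-n\psi_{z\bar z}|F|^2\big).$$
Applying this to (4.1) shows that $\psi_{z\bar z}\ge0$ and
$$S^2\psi_{z\bar z}\ge\sum_{i=2}^{k-1}\big|(i+1)\Lambda c_{i+1}-(i-1)\psi_zc_i\big|^2 .$$
The triangle inequality gives $S\sqrt{\psi_{z\bar z}}\ge\Lambda(S-\Lambda^{-1}-2|c_2|)-|\psi_z|S$. Hence
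$$\Lambda\le\sqrt{\psi_{z\bar z}}+|\psi_z|+1+2|a_2| .$$
The function $\tilde\psi=\psi+e^{-\psi/2}$ also increases with $k$, and
$$\tilde\psi_{z\bar z}\ge\frac{\psi_{z\bar z}+|\psi_z|^2}{4\Lambda}\ge\frac\Lambda{16}-1-|a_2|^2. \tag{4.2}$$
Over compact subsets of the chart, $1+|a_2|^2\le C\omega_1/\omega$.

*Gluing.* Choose finitely many smooth functions $\chi_\alpha$ on $X_1$, compactly supported in charts, with $\sum\chi_\alpha^2=1$. Set
$$\Psi_k=\log\sum_\alpha\chi_\alpha^2e^{\tilde\psi^\alpha}.$$
The change-of-chart estimate gives (2). In particular, $\Psi_k$ is an exhaustion.

Apply (2.1) to this sum. Its weights are at most $C\chi_\alpha^2$, and $\chi_\alpha^2\,dd^c\log\chi_\alpha^2$ is a bounded form on $X_1$. So (4.2) gives (3), first on a dense open set and then everywhere by continuity.

Finally, (2.3) gives $|a_i|^2\le C_ke^{(2i-1)w_k}$ for $2\le i\le k$. Since $(2i-1)/(i-1)\le3$, this proves (1). ∎

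### The leafwise Poincaré metric

Put $\Psi=\lim\Psi_k$. The sets $\{\Psi\le B\}$ are compact, and $\{\Psi<\infty\}$ is the set of convergent formal curves. Each such curve is a graph of bounded slope over a disc of radius $C^{-1}e^{-\Psi/2}$, in one of finitely many charts. It is tangent to $V$ by the identity theorem.

Analytic continuation of immersed germs partitions $\{\Psi<\infty\}$ into Riemann surfaces, which we call *leaves*. Let $\rho$ be the metric induced by $|dt|^2/(1-|t|^2)^2$ on leaves covered by $\mathbb D$, and let $\rho=0$ on the other leaves. Then
$$\rho/\omega\le Ce^{\Psi},\qquad\kappa_\rho=\rho/(\pi\omega)\quad\text{where }\rho>0. \tag{4.3}$$

The function $\rho/\omega$ is Borel. Indeed, $\{\rho/\omega<a\}$ is the set of germs at $0$ of immersions $f$ tangent to $V$, defined near $\overline{\mathbb D}$, with $\omega(f'(0))>1/a$. By Ascoli's theorem this set is $\sigma$-compact.

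**Proposition 7.** *Let $\mu$ be a harmonic jet measure with $e_\infty<\infty$. Then $\mu$-almost every formal curve converges. If moreover $\rho>0$ almost everywhere, then*
$$\frac1\pi\int\frac\rho\omega\,d\mu\le e_1+3(e_\infty-e_1).$$

*Proof.* Put $E=3(e_\infty-e_1)$. Lemma 3(3), applied to $\Psi_k-3w_k$, gives $\int\Delta\Psi_k\le E$. By Lemma 6(3) and monotone convergence, $e^{\Psi/2}\in L^1(\mu)$. This proves the first assertion.

*An inequality for cylinder functions.* Let $F$ be a cylinder function that is bounded above. For large $k$, the function $\Gamma(F-\Psi_k)$ has compact support in $X_k^\circ$. Therefore $\int\Gamma'(F-\Psi_k)(\Delta F-\Delta\Psi_k)\le0$. Since $\Delta\Psi_k+q\ge0$ and $0\le\Gamma'\le1$,
$$\int\Gamma'(F-\Psi_k)(\Delta F+q)\le E+\int q .$$
Suppose $F$ has order $l\geq1$. For $k>l$, the integrand is supported over the compact set $\{\Psi_{l+1}\le\sup F\}$, where $\Delta F+q$ is bounded. Dominated convergence gives
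$$\int\Gamma'(F-\Psi)(\Delta F+q)\le E+\int q. \tag{4.4}$$

*Approximation.* Fix $a>0$ and put $v=\log(a+\rho/\omega)$. This is a Borel function that is smooth on leaves. Fix $\mathcal K=\{\Psi\le B\}$. We show that $v$ is a limit of cylinder functions for the seminorm
$$\|F\|=\big\|\,|F|+|\nabla F|+|\Delta F|\,\big\|_{L^2(\mathcal K,\mu)}.$$

Using a partition of unity on $X_1$, we may replace $\mathcal K$ by its part $\mathcal K_0$ over a compact subset of a chart. For some $r>0$, all $x\in\mathcal K_0$ extend as graphs over $|z-z(x)|\le3r$, staying in a compact part of the chart. Let $x_t$ be the germ of this graph over $z(x)+t$. Its coefficients are
$$a_i(x_t)=\sum_{l\ge i}\binom li a_l(x)\,t^{l-i}. \tag{4.5}$$

On this graph, $\rho=|p'|^2|dt|^2/(1-|p|^2)^2$ for a holomorphic map $p:\mathbb D_{3r}\to\mathbb D$ with $p(0)=0$. By the Schwarz lemma and Cauchy's estimates, $v(x_t)$ and its derivatives of each order are bounded for $|t|\le2r$, uniformly in $x$.

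For $\chi\in C_c^\infty(\mathbb D_r)$, put $(\phi*\chi)(x)=\int\phi(x_t)\chi(t)\,dA(t)$. We make three successive approximations.

1. As $\chi$ runs through an approximate identity, $\|v*\chi-v\|\to0$.
2. Fix $\chi$. Derivatives along leaves can be moved onto $\chi$, so $\|\phi*\chi\|\le C_\chi\|\phi\|_{L^2(m)}$. Here $m$ is the image of $\mu|_{\mathcal K_0}\otimes dA|_{\mathbb D_r}$ under $(x,t)\mapsto x_t$, and it has compact support. By Stone–Weierstrass, $v$ is an $L^2(m)$-limit of real polynomials $\phi$ in finitely many of the coordinates $z,a_i$ and their conjugates.
3. For such a polynomial $\phi$, truncating (4.5) at $l\le k$ turns $\phi*\chi$ into a cylinder function. The truncated series are holomorphic along leaves. They converge uniformly for $|t|\le r$ at all the germs $x_\sigma$ with $x\in\mathcal K_0$ and $|\sigma|\le r$. So these cylinder functions converge to $\phi*\chi$ in the seminorm.

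This proves the approximation claim.

*Conclusion.* By (4.3), $v\le\Psi+C_0$. For $0<\varepsilon<1$ and $R>0$, put $F=(1-\varepsilon)(v-C_0)+R$, and take $B>R/\varepsilon$. Then $F\le\Psi$ outside $\mathcal K$, and $\sup_{\mathcal K}F<B$.

Choose a smooth function $\tau\le B$, with bounded first and second derivatives, that is the identity near $(-\infty,\sup_{\mathcal K}F]$. Approximate $F$ in the seminorm by cylinder functions $F_n$, and apply (4.4) to $\tau(F_n)$. The integrands vanish outside $\mathcal K$, and
$$\Delta\tau(F_n)=\tau'(F_n)\Delta F_n+\tau''(F_n)|\nabla F_n|^2\longrightarrow\Delta F\quad\text{in }L^1(\mathcal K,\mu).$$
Hence (4.4) holds for $F$.

By (2.1) and (4.3),
$$\kappa_\omega+\Delta v\ge\frac{\rho}{\rho+a\omega}\cdot\frac{\rho}{\pi\omega}+\frac{a\omega}{\rho+a\omega}\,\kappa_\omega. \tag{4.6}$$
In particular, $\Delta v\ge-|\kappa_\omega|\in L^1(\mu)$. Let $R\to\infty$ in (4.4), using Fatou's lemma, and then let $\varepsilon\to0$. We obtain $\int\Delta v\le E$. Finally, integrate (4.6), use $\int\kappa_\omega=e_1$, and let $a\to0$. ∎

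The constant $3$ does not depend on the directed manifold. This lets us remove the error term by moving up the tower.

**Theorem 8.** *If $(X,V)$ is hyperbolic, every harmonic probability jet measure satisfies $e_\infty(\mu)\ge\mathfrak k/\pi$.*

*Proof.* We may assume $e_\infty<\infty$. The tower of $(X_j,V_j)$ is $(X_{j+k})_k$, and its regular loci contain the $X_{j+k}^\circ$. So $\mu'=(\omega_j/\omega)\mu$ is a harmonic jet measure for $(X_j,V_j,\omega_j)$. Its currents are the $T_{j+k}$, and $e_k(\mu')=e_{j+k}(\mu)$.

Almost every leaf in $X_j$ projects to a nonconstant curve in $X$ tangent to $V$. By hyperbolicity, such a leaf is covered by $\mathbb D$, and its Poincaré metric satisfies $\rho'\ge\mathfrak k\,\omega$. Proposition 7 gives
$$\frac{\mathfrak k}\pi\le\frac1\pi\int\frac{\rho'}{\omega_j}\,d\mu'\le e_{j+1}+3(e_\infty-e_{j+1}).$$
Let $j\to\infty$. ∎

## 5. Proofs of the main theorems

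**Lemma 9.** *For every real $c>\mathfrak c$ there is a harmonic probability jet measure with $e_\infty\le c$.*

*Proof.* Enumerate $\mathcal P=\{g^1,g^2,\dots\}$. Fix $n$, and regard $g=g^1+\dots+g^n$ as a metric of some order $k\ge n$. Extend the form $\Theta_g$ by zero on $X_k^{\rm sing}$. For $0<\varepsilon<1$, define a function on $X_{k+1}=\mathbb P(V_k)$ by
$$a=\frac{(1-\varepsilon)\Theta_g+\varepsilon\Theta_{b_k}-c\,\omega}{\omega_k}.$$
It is lower semicontinuous. Indeed, for large $C$, the function $(\Theta_g+C\omega)/\omega_k$ is nonnegative, is continuous over $X_k^\circ$, and vanishes over $X_k^{\rm sing}$.

The set $\mathcal U=\{F\in C(X_{k+1}):F<a\}$ is nonempty, open and convex. It contains no function $-dd^c\phi/\omega_k$ with $\phi\in C^\infty(X_k)$. Otherwise the admissible metric $e^\phi g^{1-\varepsilon}b_k^\varepsilon$ would contradict $c>\mathfrak c$.

By Hahn–Banach, there is a nonzero measure $m$ that annihilates all these functions and is negative on $\mathcal U$. Since $\mathcal U$ is stable under subtracting nonnegative functions, $m$ is positive. Taking the supremum over $\mathcal U$ gives $\int a\,dm\le0$.

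Thus $\langle S,\alpha\rangle=\int(\alpha/\omega_k)\,dm$ defines a nonzero, positive, directed, $dd^c$-closed current on $X_k$, and
$$(1-\varepsilon)\int_{X_k^\circ}\Theta_g\wedge S+\varepsilon\langle S,\Theta_{b_k}\rangle\le c\,\langle S,\omega\rangle .$$
By (2.2) and $\Theta_g\ge-C\omega$, this forces $\langle S,\omega\rangle>0$. Normalize so that $\langle S,\omega\rangle=1$. For small $\varepsilon$,
$$\int_{X_k^\circ}\Theta_g\wedge S\le\frac{c+\varepsilon C_k}{1-\varepsilon}\le c+\frac1n .$$
By Lemma 3(4), the same bound holds for each of $g^1,\dots,g^n$. The currents $S^n=\mathbf 1_{X_k^\circ}S$ are $dd^c$-closed by Lemma 3(2). Apply Lemma 4 and Theorem 5. ∎

**Lemma 10.** *If $(X,V)$ is not hyperbolic, there is a closed probability jet measure with $e_\infty\le0$.*

*Proof.* We use the standard arguments for Ahlfors' lemma and McQuillan's tautological inequality. Let $f:\mathbb C\to X$ be nonconstant and tangent to $V$, with lifts $f_{[k]}$. For $x\ge1$, put
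$$\langle N_x^k,\alpha\rangle=\int_0^xdy\int_{|t|<e^y}f_{[k]}^*\alpha,\qquad A_k(x)=\langle N_x^k,\omega_k\rangle,\qquad A(x)=\langle N_x^k,\omega\rangle .$$
These currents are directed and have no mass on $X_k^{\rm sing}$. Also $A(x)\to\infty$. By Stokes' theorem and Cauchy–Schwarz, $dN_x^k$ has mass at most
$$C\int_0^x\sqrt{A_k''(y)}\,dy\le C\sqrt{xA_k'(x)} .$$

Call a subset of $[1,\infty)$ *negligible* if it has finite measure for $dx/x$. For a positive increasing function $F$, we have $\int_1^\infty F'/F^2<\infty$. So, for every $\varepsilon>0$, outside a negligible set,
$$xA_k'\le\varepsilon A_k^2,\qquad A_k''\le A_k^4 .$$

Let $g\in\mathcal P$ have order $k$. The function $\log g(f')$ is locally quasi-subharmonic, and $g(f')\le C\omega_k(f_{[k]}')$. Jensen's formula and concavity of the logarithm give, outside a negligible set,
$$\int_{X_k^\circ}\Theta_g\wedge N_x^k\le\tfrac12\log A_k''(x)+C\le2\log A_k(x)+C .$$
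Taking $g=b_k$ and using (2.2), we get $A_k\le C_k'A$ outside a negligible set.

We can therefore choose $x_n\to\infty$, avoiding finitely many negligible sets at each stage, so that $S^n=N^n_{x_n}/A(x_n)$ satisfies the hypotheses of Lemma 4 with $c=0$ and $dS_k^n\to0$. Theorem 5 completes the proof. ∎

**Proof of Theorem 2.** Suppose $g$ is admissible of order $k$ and $\Theta_g\ge c\,\omega$ on $V_k$. For every current $T$ in the definition of $\operatorname{hyp}_*^{(k)}$, Lemma 3(4) gives
$$\langle T,\Theta_{h_k}\rangle\ge\int\Theta_g\wedge T\ge c.$$
Hence $\operatorname{hyp}_*^{(\infty)}\ge\mathfrak c$.

Conversely, let $c>\mathfrak c$ and take $\mu$ from Lemma 9. Its currents show that $\operatorname{hyp}_*^{(k)}\le e_k(\mu)\le c$ for all $k$. So $\operatorname{hyp}_*^{(\infty)}=\mathfrak c$. If $(X,V)$ is hyperbolic, Theorem 8 also gives $\mathfrak k/\pi\le c$. Hence $\mathfrak c\ge\mathfrak k/\pi$. ∎

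**Proof of Theorem 1.** Theorem 2 gives (a)⇒(c), and (c)⇒(d) is immediate. If (a) fails, Lemma 10 gives $\operatorname{hyp}^{(k)}\le0$ for every $k$. This proves (d)⇒(a). The implication (b)⇒(a) is [Dem, Theorem 7.8].

Finally, assume (a). By Theorem 2 there is an admissible metric $g$, of some order $k_0$, with $\Theta_g\ge c\,\omega$ on $V_{k_0}$ and $c>0$. The same inequality holds on $V_k$ for every $k\ge k_0$. By (2.2), for small $\varepsilon>0$ the admissible metric $g^{1-\varepsilon}b_k^\varepsilon$ satisfies
$$\Theta\ge\varepsilon\varepsilon_k\,\omega_k\qquad\text{on }V_k|_{X_k^\circ}.$$
Its weights are quasi-psh, so the part of its curvature current carried by $X_k^{\rm sing}$ is positive. The inequality therefore holds on $V_k$ over all of $X_k$, in the sense of distributions. This is (b). ∎

## 6. An example and an application

The cohomological index $\underline{\operatorname{hyp}}^{(k)}$ of [DNV] is defined like $\operatorname{hyp}^{(k)}$, with one change. The condition of having no mass on $X_k^{\rm sing}$ is replaced by $\{T\}\cdot(u_l-u_{l-1})\ge0$ for $2\le l\le k$, where $u_l=c_1(L_l^{-1})$. Theorem 1 is false for this index.

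**Proposition 11.** *There is a hyperbolic projective surface such that, for every projective embedding, $\underline{\operatorname{hyp}}^{(\infty)}<0$ and $\operatorname{hyp}^{(k)}<2(3^{k-1}-1)$ for all $k$.*

*Proof.* We follow the construction of [Dem, §8]. Map a genus two curve to $\mathbb P^2$ by three general sections of a line bundle of large degree, vanishing to orders $0,5,6$ at one point. The map is birational onto a curve $Y$ with a branch $(t^5+\cdots,t^6+\cdots)$.

Among plane curves of that degree, those that are not integral, or have geometric genus at most one, form a set of codimension at least two. So all members of a general pencil through $Y$ are integral of geometric genus at least two.

Blow up the base points of the pencil. Then make a base change to a curve of genus at least two, branched away from the critical values. The result is a smooth projective surface $X\supset Y$. It is hyperbolic, since an entire curve must lie in a fibre and lift to its normalization.

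By [DNV, Proposition 5.1], $u_k\cdot Y_{[k]}$ equals $2$ minus the number of zeros of the derivative of the $(k-1)$-st lift, and is nondecreasing in $k$. Our branch has four such zeros for $k=1$ and none for $k=2$. Thus
$$u_k\cdot Y_{[k]}\le2,\qquad(u_2-u_1)\cdot Y_{[2]}\ge4 .$$
Hence $\underline{\operatorname{hyp}}^{(1)}=\operatorname{hyp}^{(1)}<0$, and $\operatorname{hyp}^{(k)}\le2$ for all $k$.

A fibre $\Phi\cong\mathbb P^1$ of $X_1\to X$ is tangent to $V_1$. Its lift $\Phi_k\subset X_k$ has $u_1\cdot\Phi_k=1$, and $u_l\cdot\Phi_k=-2$ for $2\le l\le k$. So, for $k\ge2$, the current $T=[Y_{[k]}]+\frac43[\Phi_k]$ satisfies the cohomological conditions and has $\{T\}\cdot u_k\le-2/3$. Therefore $\underline{\operatorname{hyp}}^{(k)}\le-2/(3\deg Y)$ for all $k\ge2$. ∎

Problem 9.3 of [DNV] asks for hypersurfaces of low degree with a positive index. By Theorem 1, every smooth hyperbolic hypersurface is an example, including Duval's sextic in $\mathbb P^3$ [Duv].

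In a recent preprint, Guo, Hou and Xie prove that, for all sufficiently large $n$, almost every hypersurface of degree $d\ge2n-2$ in $\mathbb P^n$ is hyperbolic [GHX, Theorem 1.1]. Granting their theorem, these hypersurfaces have $\operatorname{hyp}^{(k)}>0$ and nondegenerate negative $k$-jet curvature for large $k$. This degree range is optimal, because every hypersurface of degree at most $2n-3$ contains a line. Our argument gives no effective bound on $k$.
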